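\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\OutIsom}{OutIsom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\ad}{\mathrm{ad}^0}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\defeq}{\overset{\mathrm{def}}{=}}
\newcommand{\isoto}{\overset{\sim}{\to}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
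\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Maximal pro-$l$ Galois groups of global function fields]{Isomorphisms of maximal pro-$l$ Galois groups of global function fields: a Neukirch-Uchida theorem without roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $l$ be a prime number. We prove that every isomorphism between the maximal pro-$l$ quotients of the absolute Galois groups of two global function fields of characteristic $\neq l$ is induced by a unique isomorphism of fields. The fields need not contain a primitive $l$-th root of unity. The case where they do not is the function field counterpart of the pro-$l$ Neukirch-Uchida problem for $\mathbb{Q}$ and odd $l$, which remains open. As a consequence, the maximal pro-$\Sigma$ Galois group determines a global function field of characteristic $p$ exactly when $\Sigma$ contains a prime other than $p$. The proof first recovers the characteristic and the degrees of places, by transporting rank two local systems with pro-$l$ monodromy. It then combines the reciprocity law with an interpolation theorem in two variables to show that the resulting bijection of places comes from an algebraic correspondence.
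\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a prime number $l$. For a field $K$, write $G_K$ for its absolute Galois group; $K(l)$ for its maximal pro-$l$ extension; $G_K^l\defeq\Gal(K(l)/K)$. By a \textit{function field} we mean a global field of positive characteristic. Given Galois extensions $\Omega_1/K_1$, $\Omega_2/K_2$ and an isomorphism $\sigma:\Gal(\Omega_1/K_1)\isoto\Gal(\Omega_2/K_2)$, we shall say that a field isomorphism $\tau:\Omega_2\isoto\Omega_1$ \textit{induces} $\sigma$ if $\tau\circ\sigma(\gamma)=\gamma\circ\tau$ for all $\gamma$. Such a $\tau$ maps $K_2$ onto $K_1$. Our starting point is the following [cf.\ \cite{NSW}, Chapter XII; \cite{U}]:

\begin{thm}[Neukirch-Uchida]\label{NU}
An isomorphism between the absolute Galois groups of two global fields is induced by a unique isomorphism of separable closures.
\end{thm}

One would like to know how little of $G_K$ is needed here, and in particular whether one prime number is enough. For subgroups, Minamide, Sawada, and Tsujimura extended Theorem \ref{NU} to the algebraic extensions of $\Q$ whose Galois closure has degree not divisible by $l^\infty$ [cf.\ \cite{MST}]. Their argument passes through pro-$l$ quotients, but it takes place inside $G_\Q$, and it reads off residue characteristics from the full decomposition groups. For quotients, the question is whether $G_K^l$ itself determines $K$.

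For number fields, Shimizu treated the maximal pro-$\Sigma$ quotient when $\Sigma$ has positive upper density [cf.\ \cite{Sh1}], and Karshon and Shusterman treated the maximal pro-$l$-by-cyclotomic quotient [cf.\ \cite{KS}]. The strongest result that we know is the following [cf.\ \cite{Sh2}, Theorem A]:

\begin{thm}[Shimizu]\label{Shimizu}
Assume the weak $l$-adic Schanuel conjecture. Let $K_1,K_2$ be number fields. If $l=2$, or if one of $K_1,K_2$ has a complex place, then every isomorphism $G_{K_1}^l\isoto G_{K_2}^l$ is induced by a unique field isomorphism.
\end{thm}

The paper \cite{Sh2} reports that OpenAI has announced a proof of this conjecture, and it also announces an unconditional proof of Theorem \ref{Shimizu} when $\mu_l\subseteq K_1$. Totally real fields with $l$ odd are not covered.

For function fields, Sa\"idi and Tamagawa replaced $G_K$ by its \textit{geometrically} pro-$\Sigma$ quotient, which retains the whole Galois group of the constant field. They did so first for the set $\Sigma$ of all primes other than the characteristic, and then for sets satisfying certain largeness conditions, which no finite set satisfies [cf.\ \cite{ST1}; \cite{ST2}, Theorem C]. Our main result settles the pro-$l$ problem for function fields [cf.\ Theorem \ref{main}]:

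\begin{introthm}\label{thmA}
Let $K_1,K_2$ be function fields, and suppose that the characteristic of $K_1$ is not $l$. Then every isomorphism $G_{K_1}^l\isoto G_{K_2}^l$ is induced by a unique field isomorphism $K_2(l)\isoto K_1(l)$. In particular, $\Out(G_{K_1}^l)\cong\Aut(K_1)$.
\end{introthm}

For example, $\Out(G_{\F_p(t)}^l)\cong\PGL_2(\F_p)$ whenever $l\neq p$.

The main case of Theorem \ref{thmA} is that of a field $K$ with $\mu_l\not\subseteq K$. Then $\mu_l\not\subseteq K(l)$, so Kummer theory is unavailable at every level of the tower, and no open subgroup of $G_K^l$ has the geometric pro-$l$ Galois group as its geometric part. A set of places of density at least $1/2$ is unramified in $K(l)$ and cannot be detected by $H^2$. Moreover, $K$ has only one $\Z_l$-extension, whereas the proof of Theorem \ref{Shimizu} needs two independent ones. The field $\Q$ has the same features for odd $l$.

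Call a field \textit{$l$-closed} if it has no cyclic extension of degree $l$. Theorem \ref{thmA} has the following consequences [cf.\ Theorem \ref{closed}; Corollary \ref{sigma}]:

\begin{introthm}\label{thmB}
Let $K_1,K_2$ be as in Theorem \ref{thmA}; $\Omega_1/K_1$, $\Omega_2/K_2$ Galois extensions such that $\Omega_1,\Omega_2$ are $l$-closed. Then every isomorphism $\Gal(\Omega_1/K_1)\isoto\Gal(\Omega_2/K_2)$ is induced by a unique field isomorphism $\Omega_2\isoto\Omega_1$.
\end{introthm}

\begin{introcor}\label{corC}
Let $K$ be a function field of characteristic $p$; $\Sigma$ a set of prime numbers. Then the maximal pro-$\Sigma$ quotient of $G_K$ determines $K$ among function fields if and only if $\Sigma\not\subseteq\{p\}$.
\end{introcor}

Theorem \ref{thmB} applies, in particular, to the geometrically pro-$\Sigma$ quotient for every $\Sigma\not\subseteq\{p\}$, with no largeness condition.

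Next, we describe the proof. In the language of the Introduction of \cite{MST}, the task is to pass from ``point-theoretic'' to ``geometric''. An isomorphism $\sigma:G_{K_1}^l\isoto G_{K_2}^l$ gives a bijection $\phi$ between the places whose residue fields contain $\mu_l$. This is Neukirch's argument [cf.\ also \cite{Sh2}, \S 1]. Uchida's method would now reconstruct $K_i^\times$ by class field theory, but in our situation that group is not accessible. We proceed instead in two steps.

The first step shows that $\phi$ preserves degrees. The local groups do not record even the characteristic, so global information is needed. Using a theorem of de Jong, we construct a Zariski dense representation $G_{k(t)}^l\to\SL_2(\Qb_l)$. We pull it back along functions $f\in K_1$ and transport it by $\sigma$. By the work of Drinfeld and Lafforgue, the Frobenius eigenvalues are algebraic on both sides, and the six exponentials theorem gives the equality of characteristics. [Transcendence of $l$-adic logarithms is used for a similar purpose in \cite{Sh2}, following an idea of Takahashi.] Varying $f$ then controls the degrees.

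The second step uses only abelian characters. For $f\in K_1$ and $g\in K_2$, we form a power residue symbol of the fiber $f=a$ against the fiber $g=b$, where $a,b$ lie in a large finite field. Computed in $K_1$, the symbol is a rational function of $a$. Computed in $K_2$, it is a rational function of $b$. After taking a suitable power, both functions have small degree and few zeros and poles. An interpolation theorem [cf.\ Theorem \ref{interp}] then places a positive proportion of the graph of $\phi$ on a curve of bounded degree, and this curve turns out to give an isomorphism. The prototype of this kind of rigidity is the theorem of Carlitz and McConnel on permutations of a finite field that preserve the power residue classes of differences [cf.\ \cite{C}, \cite{Mc}]. The opening step of the interpolation adapts the Berlekamp-Welch argument, as used in bivariate low degree testing [cf.\ \cite{PS}].

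Both steps depend on positive characteristic. We prove nothing here about totally real number fields.

The local theory occupies \S 1. The local system is constructed in \S 2 and applied to degrees in \S 3. In \S 4, which can be read independently, we prove the interpolation theorem. The correspondence is built in \S 5, and Theorems \ref{thmA}, \ref{thmB} and Corollary \ref{corC} are deduced in \S 6.

\section*{Notations and conventions}

\textbf{Numbers:} We regard $\Qb$ as a subfield of $\Qb_l$, and write $\log$ for the $l$-adic logarithm. A \textit{principal unit} is an element $z\in\Qb_l$ with $|z-1|<1$; it can be raised to any exponent in $\Z_l$. Write $T_n\in\Z[X]$ for the monic polynomial with $T_n(z+z^{-1})=z^n+z^{-n}$.

\textbf{Fields:} Let $K$ be a function field of characteristic $p$. Write $k_K$ for its constant field. For a place $v$ of $K$, write $k(v)$ for the residue field; $Nv\defeq\#k(v)$; $d_v\defeq[k(v):\F_p]$; $F_v$ for an arithmetic Frobenius element at $v$, in a Galois group that will be clear from the context. A character $\chi$ of $G_K$ is evaluated on divisors prime to its ramification by setting $\chi(v)\defeq\chi(F_v)$.

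\textbf{Groups:} Homomorphisms and representations are continuous. For a set $\Sigma$ of primes, $G^\Sigma$ is the maximal pro-$\Sigma$ quotient of $G$. We write $\OutIsom$ for the set of isomorphisms modulo inner automorphisms.

\textbf{Class field theory:} Besides the reciprocity law and Chebotarev's theorem, we use the following facts for $p\neq l$ [cf.\ \cite{NSW}, Chapters VIII, IX].
\begin{itemize}
\item[(GW)] For a finite set $S$ of places and a finite abelian $l$-group $A$, the map $\Hom(G_K,A)\to\prod_{v\in S}\Hom(G_{K_v},A)$ is surjective.
\item[(H)] The map $H^2(G_K,\F_l)\to\bigoplus_vH^2(G_{K_v},\F_l)$ is injective.
\item[(F)] An abelian extension of $K$ of finite conductor is finite over a constant extension. The constant $\Z_l$-extension is the only $\Z_l$-extension of $K$.
\end{itemize}

\section{Visible places and the local correspondence}

This section collects the local theory. The arguments are standard, and we include them for completeness. Let $K$ be a function field of characteristic $\neq l$.

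\begin{defi}
Let $m$ be a positive integer. We shall say that a place $v$ of $K$ is \textit{$m$-visible} if $l^m$ divides $Nv-1$, i.e., if $v$ splits completely in $K(\mu_{l^m})$. We abbreviate ``$1$-visible'' to \textit{visible}.
\end{defi}

Residue degrees in $K(l)/K$ are powers of $l$. Hence a place of a finite subextension is visible if and only if the place of $K$ below it is, and we use the same word for places of $K(l)$. For a place $v$ of $K(l)$, write $I_v\subseteq D_v\subseteq G_K^l$ for the inertia and decomposition groups. By (GW), applied to all finite subextensions, $D_v$ is the full maximal pro-$l$ Galois group of the completion. Thus $I_v=\{1\}$ and $D_v\cong\Z_l$ if $v$ is not visible. If $v$ is visible, then $I_v\cong D_v/I_v\cong\Z_l$, and Frobenius acts on $I_v$ as multiplication by $N(v|_K)$.

\begin{lem}\label{local}
The following hold:
\begin{enumerate}
\item If $v\neq w$ are places of $K(l)$, then $D_v\cap D_w=\{1\}$.
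\item If a closed subgroup $H\subseteq G_K^l$ is an extension of $\Z_l$ by $\Z_l$, then $H\subseteq D_v$ for a visible place $v$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with (i). Suppose that $D_v\cap D_w$ has a nontrivial character with values in $\F_l$. Extend it to a character $\chi$ of an open subgroup $G_L^l\supseteq D_v\cap D_w$. By compactness, we may take this subgroup so small that $v|_L\neq w|_L$. By (GW), some character of $G_L^l$ agrees with $\chi$ on $D_v\cap G_L^l$ and is trivial on $D_w\cap G_L^l$. This is a contradiction.

We turn to (ii). A nonzero class in $H^2(H,\F_l)\cong\F_l$ comes from a class $c$ on an open subgroup containing $H$. Let $G_L^l\supseteq H$ run over the smaller open subgroups. Since $H^1(G_{K(l)},\F_l)=0$, inflation $H^2(G_L^l,\F_l)\to H^2(G_L,\F_l)$ is injective. So, by (H), the places of $L$ at which $c$ is locally nonzero form a nonempty finite set. These sets form an inverse system. Passing to the limit, we find $v$ with $H^2(H\cap D_v,\F_l)\neq0$. Such a $v$ is visible. Moreover, $H\cap D_v$ is open in $H$, because the other closed subgroups of $H$ are trivial or isomorphic to $\Z_l$. Therefore $D_v\cap D_{hv}\neq\{1\}$ for $h\in H$, and (i) gives $h\in D_v$.
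\end{proof}

\begin{prop}\label{corr}
Let $K_1,K_2$ be function fields of characteristics $p_1\neq l$ and $p_2$; $\sigma:G_{K_1}^l\isoto G_{K_2}^l$ an isomorphism. Then $p_2\neq l$, and the following hold:
\begin{enumerate}
\item There is a unique bijection $\phi$ between the visible places of $K_1(l)$ and those of $K_2(l)$ such that $\sigma(D_v)=D_{\phi(v)}$. It is $\sigma$-equivariant, and $\sigma(I_v)=I_{\phi(v)}$. It induces bijections, written $v\mapsto\phi(v)=v'$, between the visible places of corresponding finite subextensions.
\item For each visible place $v$ of $K_1$, there is $\nu_v\in\Z_l^\times$ such that $\sigma(F_v)=F_{v'}^{\nu_v}$ modulo inertia. It does not change when $v$ is replaced by a place above it in a finite subextension. We have
\[
Nv=(Nv')^{\nu_v},\qquad \nu_v=\frac{d_v}{d_{v'}}\cdot\frac{\log p_1}{\log p_2}.
\]
In particular, $v$ is $m$-visible if and only if $v'$ is.
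\item The constant $\Z_l$-extensions of $K_1$ and $K_2$ correspond under $\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
If $p_2=l$, then $G_{K_2}^l$ is a free pro-$l$ group [cf.\ \cite{NSW}, Chapter VI, \S 1], whereas $G_{K_1}^l$ has closed subgroups that are not free. So $p_2\neq l$. By Lemma \ref{local}, the groups $D_v$ with $v$ visible are distinct, and they are the maximal closed subgroups that are extensions of $\Z_l$ by $\Z_l$. The subgroup $I_v$ is the inverse image of the torsion of $D_v^{\mathrm{ab}}$. This gives (i). For (ii), note that residue degrees are indices in $D_v/I_v$, and hence are preserved. The first formula compares the actions of Frobenius on $I_v$ and $I_{v'}$, and the second is its logarithm. Assertion (iii) follows from (F).
\end{proof}

\section{A local system with pro-$l$ monodromy}

The aim of this section is to construct a large representation of $G_{k(t)}^l$ and to show that its Frobenius eigenvalues are sufficiently general. Let $K$ be a function field and $k$ a finite field, both of characteristic $p\neq l$. We first state the two theorems that we need.

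\begin{thm}[Drinfeld, Lafforgue, Deligne; cf.\ \cite{L}, Th\'eor\`eme VII.6; \cite{De}, Th\'eor\`eme 9.8]\label{laff}
Let $\rho:G_K\to\SL_2(\Qb_l)$ be irreducible and unramified outside a finite set $S$. Then the following hold:
\begin{enumerate}
\item The traces $\tr\rho(F_v)$, $v\notin S$, generate a number field.
\item For each prime $s\neq p$ [possibly $s=l$] and each embedding $\iota:\Qb\hookrightarrow\Qb_s$, there is an irreducible $\rho_\iota:G_K\to\SL_2(\Qb_s)$, unramified outside $S$, such that $\tr\rho_\iota(F_v)=\iota(\tr\rho(F_v))$ for $v\notin S$.
\item If $\gamma$ lies in an inertia group, then the eigenvalues of $\rho(\gamma)$ are roots of unity, and $\iota$ maps them to the eigenvalues of $\rho_\iota(\gamma)$.
\end{enumerate}
\end{thm}

\begin{thm}[de Jong; cf.\ \cite{dJ}, Theorems 1.2, 3.5; \cite{BK}, \S 1]\label{dejong}
Suppose that $l$ is odd. Let $V$ be a smooth geometrically connected curve over $k$; $\mathbb{K}$ a finite field of characteristic $l$; $\overline{\rho}:\pi_1(V)\to\GL_2(\mathbb{K})$ a representation that is absolutely irreducible on the geometric fundamental group; $\eta$ the Teichm\"uller lift of $\det\overline{\rho}$. Then the universal ring for deformations of $\overline{\rho}$ with determinant $\eta$ is finite and flat over $\Z_l$.
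\end{thm}

\begin{defi}
We shall say that a representation of $G_K$ is \textit{dense} if it is ramified at only finitely many places and its image is a Zariski dense subgroup of $\SL_2(\Qb_l)$.
\end{defi}

This property is inherited by open subgroups.

\begin{lem}\label{small}
Let $\rho:G_K\to\GL_2(\Qb_l)$ be irreducible and finitely ramified, with determinant of finite order. Suppose that its image in $\PGL_2$ is not Zariski dense. Then $\rho$ has finite image. Moreover, $\rho$ is induced from a quadratic extension, or its projective image is $A_4$, $S_4$, or $A_5$.
\end{lem}

\begin{proof}
The second assertion follows from the classification of algebraic subgroups of $\PGL_2$. It remains to prove finiteness when $\rho=\Ind\xi$. Write $\xi^*$ for the conjugate of $\xi$. By (F), some power $\xi^n$ factors through a constant extension, so $\xi^n=(\xi^*)^n$. Since $\xi\xi^*$ is the restriction of $\det\rho$, the character $\xi^{2n}$ has finite order.
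\end{proof}

\begin{prop}\label{exist}
There is a finite extension $k'/k$ of $l$-power degree such that $G_{k'(t)}$ has a dense representation with pro-$l$ image.
\end{prop}

\begin{proof}
Suppose first that $l=2$. The $2$-adic Tate module of $y^2=x(x-1)(x-t)$ has pro-$2$ image, because the $2$-torsion is rational. By Igusa's theorem, its geometric image is open in $\SL_2(\Z_2)$. Since $\sqrt{p}$ is a principal unit, the twist by $F_v\mapsto(\sqrt{p})^{-d_v}$ has the required properties.

Now let $l$ be odd. By Zsigmondy's theorem, we can choose $k'$ containing a primitive $r$-th root of unity $\zeta$ for some prime $r\ge7$, $r\neq l$. The substitutions $t\mapsto\zeta^it^{\pm1}$ form a dihedral group $\Delta$ of order $2r$. Write $M\defeq k'(t)^\Delta$; $M'\defeq k'(t^r)$; $\eta$ for the quadratic character of $M'/M$. Choose a faithful character $\psi:\Gal(k'(t)/M')\to\mathbb{K}^\times$, where $\mathbb{K}$ is a finite field of characteristic $l$, and set $\overline{\rho}\defeq\Ind_{M'}^M\psi$. Then $\det\overline{\rho}=\eta$, and $\overline{\rho}$ is geometrically absolutely irreducible. The trace zero adjoint representation is $\ad\overline{\rho}=\eta\oplus W$, where the space $W$ of antidiagonal matrices is absolutely irreducible.

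Since $l\nmid\#\Delta$, we have $H^1(G_M,W)=\Hom_\Delta(G_{k'(t)},W)$. This group is nonzero. Indeed, take a place of $M$ that splits completely in $k'(t)$. By (GW), some homomorphism $G_{k'(t)}\to W$ is locally nontrivial at exactly one place above it, and we may average over $\Delta$. Fix a cocycle $c$ representing a nonzero class. Let $V$ be an affine curve with function field $M$ over which $\overline{\rho}$ and $c$ are unramified, and let $R$ be the ring of Theorem \ref{dejong}.

\begin{quotation}
Claim \ref{exist}.A: Some $\Qb_l$-point of $R$ gives a representation $\rho$ with Zariski dense image in $\PGL_2$.
\end{quotation}

Suppose not, and let $\rho$ be any $\Qb_l$-point. Its projective image surjects onto $\Delta$, so it is not $A_4$, $S_4$, or $A_5$. By Lemma \ref{small}, $\rho$ has finite image, and $\rho\cong\rho\otimes\eta'$ for a quadratic character $\eta'$. After reduction, $\eta'$ occurs in $\ad\overline{\rho}$, so $\eta'=\eta$. Thus $\tr\rho$ vanishes outside $G_{M'}$. Moreover, (F) and the finiteness of the image give
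\[
H^1(\pi_1(V),\ad\rho)=\Hom(\ker\rho,\ad\rho)^{\pi_1(V)}\cong(\ad\rho)^{\pi_1(V)}=0 .
\]
As $R$ is generated by traces over the Witt vectors of $\mathbb{K}$, the finite algebra $R[1/l]$ has trivial tangent spaces, and so is reduced. By flatness, $R$ embeds in a product of copies of $\Qb_l$. Hence the universal trace vanishes outside $G_{M'}$.

Apply this to the deformation $(1+uc)\overline{\rho}$ over $\mathbb{K}[u]/(u^2)$. Fix $\gamma_0\in G_M\setminus G_{M'}$. For $\gamma\in G_{k'(t)}$, we have $c(\gamma\gamma_0)=c(\gamma)+c(\gamma_0)$, whence $\tr(c(\gamma)\overline{\rho}(\gamma_0))=0$. But the $c(\gamma)$ span $W$, the matrix $\overline{\rho}(\gamma_0)$ is a nonzero element of $W$, and the trace form is nondegenerate on $W$. This contradiction proves the claim.

The restriction of such a $\rho$ to $G_{k'(t)}$ has trivial determinant and trivial reduction. It is therefore dense with pro-$l$ image.
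\end{proof}

Let $\rho$ be a dense representation of $G_{k(t)}$ with pro-$l$ image, unramified over a nonempty open subscheme $U\subseteq\mathbb{A}^1_k$. Write $E$ for the number field generated by its Frobenius traces. For a finite extension $\kappa/k$ and $x\in U(\kappa)$, write $\beta_x^{\pm1}$ for the eigenvalues of the Frobenius of $\kappa$ at $x$, and $t_x\defeq\beta_x+\beta_x^{-1}\in E$. The $\beta_x$ are principal units.

\begin{prop}\label{general}
Let $E'\supseteq E$ be a number field; $r$ a prime number. Then, for every sufficiently large finite extension $\kappa/k$, the following hold:
\begin{enumerate}
\item There is $x\in U(\kappa)$ such that no positive power of $\beta_x$ lies in $E'$.
\item There is $x\in U(\kappa)$ such that $\beta_x$ is not a root of unity and $t_x\notin T_r(E')$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $s\neq p$ run over the primes that split completely in $E'(\mu_r)$. For each, choose $\iota:\Qb\hookrightarrow\Qb_s$. The semisimplified reduction $\overline{\rho}_s$ of $\rho_\iota$ has characteristic polynomials over $\F_s$, so we may take it with values in $\SL_2(\F_s)$. By Theorem \ref{laff}, (iii), it factors through the tame fundamental group $\Pi$ of $U$, which is topologically finitely generated.

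\begin{quotation}
Claim \ref{general}.A: For all but finitely many of these $s$, the image of $\overline{\rho}_s$ is $\SL_2(\F_s)$.
\end{quotation}

By Dickson's classification, a proper subgroup of $\SL_2(\F_s)$ has a subgroup of index $\le120$ that is triangularizable over $\overline{\F}_s$. So, if the claim fails, there is one open subgroup $\Pi_0\subseteq\Pi$ on which infinitely many $\overline{\rho}_s$ are triangularizable. Write $\deg:\Pi_0\to G_{\F_p}=\widehat{\Z}$ for the natural map. By (F), its kernel on $\Pi_0^{\mathrm{ab}}$ is killed by an integer $n>0$. For closed points $y,z$ of the covering of $U$ defined by $\Pi_0$, the elements $F_y^{nd_z}$ and $F_z^{nd_y}$ then agree in $\Pi_0^{\mathrm{ab}}$. Their traces under $\rho$ are congruent modulo infinitely many primes of $E$, and hence are equal. Fixing $z$ and applying Chebotarev's theorem, we obtain
\[
\tr\rho(\gamma^{nd_z})=\tr\rho(F_z^{\,n\deg\gamma})\qquad(\gamma\in\Pi_0).
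\]
So $\tr\rho(\gamma^{nd_z})=2$ on the commutator subgroup of $\Pi_0$, whose image is Zariski dense in $\SL_2$. This is impossible, and the claim follows.

Fix $s\ge5$ as in the claim, so large that every root of unity of degree $\le2$ over $E$ has order $<s-1$. Since $\SL_2(\F_s)$ is perfect, it is also the geometric image of $\overline{\rho}_s$. Hence, for large $\kappa$, every conjugacy class is the Frobenius class of a point of $U(\kappa)$.

For (i), take a class whose eigenvalues have order $s+1$. Then $\beta_x$ is not a root of unity, and $X^2-t_xX+1$ is irreducible over $E'$. If $\beta_x^j\in E'$, then $\beta_x^j=\beta_x^{-j}$, so $j=0$.

For (ii), take a class whose eigenvalues have order $s-1$. Again $\beta_x$ is not a root of unity. Suppose that $t_x=T_r(y)$ with $y\in E'$. Then $\iota(y)\in\Z_s$ reduces to $z+z^{-1}$, where $z^{s-1}=1$ or $z^{s+1}=1$, and $z^r$ has order $s-1$. The first case is impossible because $r\mid s-1$, and the second because $s>3$.
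\end{proof}

\section{Preservation of the characteristic and of degrees}

We now transport the representation of \S 2 along $\sigma$. We shall use the \textit{$l$-adic six exponentials theorem} of Lang and Serre [cf.\ \cite{Se}]: if $x_1,x_2\in\Qb_l$ are linearly independent over $\Q$, if the same holds for $y_1,y_2,y_3\in\Qb_l$, and if the six series $\exp(x_iy_j)$ converge, then at least one of their values is transcendental.

\begin{thm}\label{degree}
In the situation of Proposition \ref{corr}, the following hold:
\begin{enumerate}
\item $p_1=p_2$.
\item For all but finitely many visible places $v$ of $K_1$, we have $\nu_v=1$ and $d_v=d_{v'}$.
\item $\#k_{K_1}=\#k_{K_2}$.
\end{enumerate}
\end{thm}

\begin{proof}
Assertion (iii) follows from (i) and (ii). Indeed, write $\#k_{K_i}=p^{n_i}$, and let $m\to\infty$ through multiples of $(l-1)n_1n_2$. The places of $K_i$ with $d_v=m$ are all visible, and their number is asymptotic to $n_ip^m/m$.

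To prove (i) and (ii), we may replace $K_1,K_2$ by corresponding finite layers of their constant $\Z_l$-extensions. So we may assume that Proposition \ref{exist} holds with $k'=k$ for both constant fields. Fix $\rho,U,E$ as in \S 2 for $k=k_{K_1}$.

Let $L_1,L_2$ be any corresponding finite layers, and let $f\in L_1$ be nonconstant. The embedding $t\mapsto f$ gives a homomorphism $G_{L_1}^l\to G_{k(t)}^l$ with open image, hence a dense representation $\rho_f$ of $G_{L_1}^l$. Put $\rho'\defeq\rho_f\circ\sigma^{-1}$. Only visible places ramify in $K_2(l)$, so $\rho'$ is finitely ramified by Proposition \ref{corr}, (i). Thus $\rho'$ is dense too. Let $v$ be a visible place of $L_1$ with $f(v)\in U(k(v))$, and write $\beta_v\defeq\beta_{f(v)}$. Then $\rho'$ is unramified at $v'$, and $\rho'(F_{v'})$ has an eigenvalue $\beta'_v$ with
\begin{equation}\label{eigen}
\beta_v=(\beta'_v)^{\nu_v}.
\end{equation}
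The number $\beta'_v$ is a principal unit, and it is algebraic by Theorem \ref{laff}, (i). Put $t'_v\defeq\beta'_v+(\beta'_v)^{-1}$. By weak approximation, we are free to prescribe $f(v)$ at finitely many places.

We now prove (i). Applying Proposition \ref{general}, (i), three times, and enlarging $E'$ each time, we find $f\in K_1$ and visible places $v_1,v_2,v_3$ such that the $\beta_{v_j}$ are multiplicatively independent. Write $\nu\defeq\log p_1/\log p_2$, and $y_j\defeq n\log\beta_{v_j}$ for a sufficiently divisible integer $n>0$. The $y_j$ are linearly independent over $\Q$. By (\ref{eigen}) and Proposition \ref{corr}, (ii), the numbers $\exp(y_j)$ and $\exp(y_j/\nu)$ are integral powers of $\beta_{v_j}$ and $\beta'_{v_j}$, respectively. The six exponentials theorem gives $\nu\in\Q$. Thus $p_1$ and $p_2$ are multiplicatively dependent, which proves (i). From now on, we have $\nu_v=d_v/d_{v'}$.

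\begin{quotation}
Claim \ref{degree}.A: Let $L_1,f$ be as above; $\iota\in\Gal(\Qb/E)$. Then there is a character $\epsilon_\iota:G_{L_2(\mu_l)}\to\{\pm1\}$ such that $\iota(t'_v)=\epsilon_\iota(F_{v'})t'_v$ for all visible $v$ with $f(v)\in U$. If $l$ is odd, then $\epsilon_\iota$ is everywhere unramified.
\end{quotation}

Write $\rho''\defeq\rho'_\iota$ for the $l$-adic representation of $G_{L_2}$ given by Theorem \ref{laff}, (ii). If it had finite image, the eigenvalues of $\rho'$ would be roots of unity of bounded order. So $\rho''$ is dense by Lemma \ref{small}. We have $\iota(\beta_v)=\beta_v^{\pm1}$ and $(\beta'_v)^{d_v}=\beta_v^{d_{v'}}$. Hence $\iota(\beta'_v)=\zeta_v(\beta'_v)^{\pm1}$ for a root of unity $\zeta_v$. The degree of $\zeta_v$ is bounded by Theorem \ref{laff}, (i), so a single integer $n>0$ kills all $\zeta_v$. By Chebotarev's theorem,
\[
\tr\rho'(\gamma^n)=\tr\rho''(\gamma^n)\qquad(\gamma\in G_{L_2(\mu_l)}).
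\]
The Zariski closure of the image of $G_{L_2(\mu_l)}$ in $\PGL_2\times\PGL_2$ is therefore a proper subgroup that surjects onto both factors. By Goursat's lemma, it is the graph of an automorphism of $\PGL_2$, which is inner. After conjugation, we thus have $\rho''=\epsilon_\iota\rho'$ on $G_{L_2(\mu_l)}$ for a character $\epsilon_\iota$ with $\epsilon_\iota^2=1$. Finally, by Theorem \ref{laff}, (iii), the eigenvalues of inertia elements under both $\rho'$ and $\rho''$ have $l$-power order. For odd $l$, this forces $\epsilon_\iota$ to be unramified. The claim is proved.

\begin{quotation}
Claim \ref{degree}.B: For every visible $v$, the numerator of $\nu_v$ is $1$ or $2$.
\end{quotation}

Write $\nu_v=n/m$, where $m,n$ are coprime positive integers; they are prime to $l$. Suppose that $n\nmid2$. Then there is a prime $r\mid n$ such that $n/r\equiv n\pmod 2$. Passing to a layer $L_1$, we can make $k(v)$ as large as we please without changing $\nu_v$. By Proposition \ref{general}, (ii), we can then choose $f$ such that $\beta\defeq\beta_v$ is not a root of unity and $\beta+\beta^{-1}\notin T_r(E)$. Write $\beta'\defeq\beta'_v$ and $\delta\defeq(\beta')^{1/m}$. Then $\beta=\delta^n$ and $\beta'=\delta^m$, so $\delta$ is a product of integral powers of $\beta$ and $\beta'$.

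Let $\iota\in\Gal(\Qb/E)$. By Claim \ref{degree}.A, we have $\iota(\beta)=\beta^e$ and $\iota(\beta')=\pm(\beta')^{e'}$ with $e,e'\in\{\pm1\}$. Since $\beta^m=(\beta')^n$ is not a root of unity, $e=e'$. So $\iota(\delta)=\epsilon\delta^e$ with $\epsilon\in\{\pm1\}$, and $\epsilon^n=1$. Then also $\epsilon^{n/r}=1$. It follows that $y\defeq\delta^{n/r}+\delta^{-n/r}$ lies in $E$. But $T_r(y)=\beta+\beta^{-1}$, a contradiction.

\begin{quotation}
Claim \ref{degree}.C: Only finitely many visible places $v$ of $K_1$ have $\nu_v=2$.
\end{quotation}

Suppose that there are infinitely many. Then $l$ is odd. The field $K_2(\mu_l)$ has only finitely many unramified quadratic characters. So, after choosing Frobenius elements, we find an infinite set $\mathcal{V}$ of places with $\nu_v=2$ such that each of these characters takes a constant value on the $F_{v'}$, $v\in\mathcal{V}$. Choose $v_1\in\mathcal{V}$ and $x_1\in U(k(v_1))$, and put $E'\defeq E(\beta_{x_1}^{1/2})$. By Proposition \ref{general}, (ii), there are $v_2\in\mathcal{V}\setminus\{v_1\}$ and $x_2\in U(k(v_2))$ with $t_{x_2}\notin T_2(E')$. Take a nonconstant $f\in K_1$ with $f(v_j)=x_j$ for $j=1,2$.

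By (\ref{eigen}), $t'_{v_1}\in E'$. Also $t'_{v_1}\neq0$, since $t'_{v_1}$ reduces to $2$ in $\overline{\F}_l$. Thus Claim \ref{degree}.A gives $\epsilon_\iota(F_{v_2'})=\epsilon_\iota(F_{v_1'})=1$ for every $\iota\in\Gal(\Qb/E')$. Hence $t'_{v_2}\in E'$. But $T_2(t'_{v_2})=t_{x_2}$, a contradiction.

Assertion (ii) follows from Claims \ref{degree}.B and \ref{degree}.C, applied to $\sigma$ and to $\sigma^{-1}$.
\end{proof}

\section{Interpolation of rational functions with few zeros and poles}

In this section, $\F$ is an algebraically closed field of characteristic $p>0$. For a nonzero rational function $u$ in one variable over $\F$, write $\deg u$ for the larger of the degrees of its numerator and denominator; $\Supp(u)\subseteq\F$ for the set of its finite zeros and poles.

Fix an integer $C\ge1$ and a real number $\lambda\ge1$, and put $\varepsilon\defeq1/(100C)$. Let $\cA,\cB\subseteq\F$ be finite sets whose cardinalities $n_1,n_2$ satisfy
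\[
n_1,n_2\ge(C+1)/\varepsilon,\qquad \lambda^{-1}\le n_1/n_2\le\lambda .
\]
We consider functions $u_a\in\F(Y)^\times$ for $a\in\cA$, and $w_b\in\F(X)^\times$ for $b\in\cB$, subject to the following conditions:
\begin{itemize}
\item[(a)] $\deg u_a\le\varepsilon n_2$ and $\deg w_b\le\varepsilon n_1$.
\item[(b)] $\#\Supp(u_a)\le C$ and $\#\Supp(w_b)\le C$.
\item[(c)] The values $u_a(b)$ and $w_b(a)$ are finite and equal, except on a subset of $\cA\times\cB$ with at most $C$ elements in each row and in each column.
\item[(d)] No $C+1$ of the $w_b$ are proportional to one another.
\end{itemize}

\begin{lem}\label{glue}
There are coprime polynomials $A,B\in\F[X,Y]$, of degree $\le6\varepsilon n_1$ in $X$ and $\le6\varepsilon n_2$ in $Y$, and subsets $\cA'\subseteq\cA$, $\cB'\subseteq\cB$, of cardinalities at least $(1-6\varepsilon)n_1$ and $(1-6\varepsilon)n_2$, with the following property. For $a\in\cA'$ and $b\in\cB'$, the polynomials $B(a,Y)$ and $B(X,b)$ are nonzero, and
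\[
u_a=A(a,Y)/B(a,Y),\qquad w_b=A(X,b)/B(X,b).
\]
\end{lem}

\begin{proof}
Put $\delta_i\defeq\lfloor\varepsilon n_i\rfloor+C+1\le2\varepsilon n_i$. Choose subsets $\cA_1\subseteq\cA$, $\cB_1\subseteq\cB$ of cardinalities $4\delta_1$, $4\delta_2$. Since $2(3\delta_1+1)(3\delta_2+1)>16\delta_1\delta_2$, there are polynomials $A,B$ of bidegree $\le(3\delta_1,3\delta_2)$, not both zero, with $A(a,b)=u_a(b)B(a,b)$ at all nonexceptional points of $\cA_1\times\cB_1$.

For $a\in\cA_1$, the numerator of $A(a,Y)-u_aB(a,Y)$ has degree $\le4\delta_2-C-1$ and at least $4\delta_2-C$ zeros. So it is zero. The same count, using the points of $\cA_1$, now gives $A(X,b)=w_bB(X,b)$ for every $b\in\cB$. Repeating it gives $A(a,Y)=u_aB(a,Y)$ for every $a\in\cA$. On each of these lines, $A$ vanishes identically if and only if $B$ does. Hence $A$ and $B$ are both nonzero, and there are at most $3\delta_1$ such values of $a$ and at most $3\delta_2$ such values of $b$. Discard these values, and divide $A,B$ by their greatest common divisor.
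\end{proof}

\begin{lem}\label{factor}
The polynomial $AB$ has an irreducible factor $Z$ that involves both variables and satisfies $\min(\deg_XZ,\deg_YZ)\le2C$.
\end{lem}

\begin{proof}
By (d), $A/B$ is not the product of a function of $X$ and a function of $Y$. So we may write
\[
A/B=P_1(X)\,P_2(Y)\,P_0(X,Y)^{p^i},
\]
where every irreducible factor of the rational function $P_0$ involves both variables, and one such factor $Z$ has exponent prime to $p$. As $Z$ is not a $p$-th power, one of its partial derivatives is nonzero. The rest of the argument is symmetric in $X$ and $Y$, so suppose that $\partial_YZ\neq0$.

Fix $a_1\in\cA'$, and put $P\defeq P_0(X,Y)/P_0(a_1,Y)$. Then $\partial_YP/P=A_1/B_1$, where $A_1,B_1$ are polynomials of degree $\le12\varepsilon n_1$ in $X$, and $B_1(a,Y)\neq0$ for $a\in\cA'$. For such $a$, the function $P(a,Y)^{p^i}$ is proportional to $u_a/u_{a_1}$. By (b), the logarithmic derivative of $P(a,Y)$ is therefore a quotient of polynomials of degree $\le2C$. Hence the $4C+2$ polynomials
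\[
Y^jA_1,\quad Y^jB_1\qquad(0\le j\le2C)
\]
become linearly dependent over $\F$ at $X=a$. The minors of size $4C+2$ of their coefficient matrix are polynomials in $X$ of degree at most $12(4C+2)\varepsilon n_1\le0.72\,n_1<\#\cA'$. So these minors vanish identically. Thus $\partial_YP/P$ is a quotient of elements of $\F(X)[Y]$ of degree $\le2C$. It has a pole along $Z$, since the exponent of $Z$ is prime to $p$ and $Z\nmid\partial_YZ$. Therefore $\deg_YZ\le2C$.
\end{proof}

\begin{thm}\label{interp}
Under conditions (a)--(d), there are an integer $s$ [possibly negative] and an irreducible polynomial $\Phi\in\F[X,Y]$, of degree between $1$ and $2C\lambda$ in each variable, such that one of the following holds:
\begin{itemize}
\item[(1)] For at least $n_2/2$ elements $b\in\cB$, there is $x\in\Supp(w_b)$ with $\Phi(x^{p^s},b)=0$.
\item[(2)] For at least $n_1/2$ elements $a\in\cA$, there is $y\in\Supp(u_a)$ with $\Phi(a^{p^s},y)=0$.
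\end{itemize}
\end{thm}

\begin{proof}
Let $Z$ be as in Lemma \ref{factor}, and write $\alpha\defeq\deg_XZ$, $\beta\defeq\deg_YZ$. We prove (1) under the assumption $\beta n_1\le\alpha n_2$. In the opposite case, the same argument with $X$ and $Y$ interchanged gives equations $\Phi(a,y^{p^s})=0$, and (2) follows by taking $p^s$-th roots.

Since $\min(\alpha,\beta)\le2C$, our assumption gives $\beta\le2C\lambda$. We use $A$ and $B$ only through $\Supp(w_b)$, so we may suppose that $Z\mid A$. Write $Z=\Phi(X^{p^s},Y)$ with $s\ge0$ and $\partial_X\Phi\neq0$. Then $\Phi$ is irreducible, of degree $\alpha_0\defeq\alpha/p^s$ in $X$. Remove from $\cB'$ the at most $\beta\le6\varepsilon n_2$ zeros of the leading coefficient of $Z$ in $X$, and call the remaining set $\cB''$. Let $\mathcal{Z}$ be the set of $(x,b)\in\F\times\cB''$ with $Z(x,b)=0$. For such a point, write $\mu(x,b)$ for the multiplicity of $x^{p^s}$ as a root of $\Phi(X,b)$. Then
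\begin{equation}\label{total}
\sum_{\mathcal{Z}}\mu\ge(1-12\varepsilon)\alpha_0n_2 .
\end{equation}

The intersection multiplicity at $(x,b)$ of two coprime polynomials $G,H$ is at least $\min(\ord_xG(X,b),\ord_xH(X,b))$, as one sees by reducing modulo $Y-b$. We combine this with B\'ezout's theorem on $\mathbb{P}^1\times\mathbb{P}^1$. For $\Phi$ and $\partial_X\Phi$, we obtain
\begin{equation}\label{mult}
\sum_{\mathcal{Z}}(\mu-1)\le2\alpha_0\beta\le12\varepsilon\alpha_0n_2 .
\end{equation}
Next, let $\mathcal{Z}_0\subseteq\mathcal{Z}$ consist of the points with $x\notin\Supp(w_b)$. At such a point, $\ord_xB(X,b)=\ord_xA(X,b)\ge\ord_xZ(X,b)=p^s\mu$. For $Z$ and $B$, we therefore obtain
\begin{equation}\label{cancel}
\sum_{\mathcal{Z}_0}\mu\le p^{-s}\cdot6\varepsilon(\alpha n_2+\beta n_1)\le12\varepsilon\alpha_0n_2 .
\end{equation}
By (\ref{total})--(\ref{cancel}), the set $\mathcal{Z}\setminus\mathcal{Z}_0$ has at least $(1-36\varepsilon)\alpha_0n_2\ge\alpha_0n_2/2$ elements. Each $b$ contributes at most $C$ of them, so $\alpha_0\le2C$. Each $b$ also contributes at most $\alpha_0$ of them, so at least $n_2/2$ values of $b$ occur.
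\end{proof}

\section{Algebraic correspondences via the reciprocity law}

Here we apply \S 4 to power residue symbols. We return to the situation of Proposition \ref{corr}. Write $p$ for the common characteristic; $\F\defeq\overline{\F}_p$; $S$ for the finite set of visible places $v$ of $K_1$ with $\nu_v\neq1$ [cf.\ Theorem \ref{degree}]. Throughout the section, we assume:
\begin{itemize}
\item[$(*)$] There are nonconstant $f\in K_1$ and $g\in K_2$ whose poles are simple and rational over the constant fields, and no pole of $f$ lies in $S$.
\end{itemize}
By the Riemann-Roch theorem, $(*)$ holds for all sufficiently high layers of the constant $\Z_l$-extensions. Indeed, the number of rational places tends to infinity in these layers, while the number of places above $S$ is bounded.

Embed $k_{K_1}$ and $k_{K_2}$ in $\F$. They have the same image $k$. Write $k_n\subseteq\F$ for the extension of $k$ of degree $l^n$, and identify $K_{i,n}\defeq K_i\otimes_kk_n$ with the $n$-th layer over $K_i$. Put
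\[
d\defeq[k(\mu_l):k],\qquad\kappa\defeq k_n(\mu_l),\qquad q\defeq\#k_n,\qquad Q\defeq\#\kappa=q^d .
\]
We let $n\to\infty$, and ``bounded'' means bounded independently of $n$.

Let $X_i$ be the smooth proper model of $K_i$, regarded as a curve \textit{over $\F_p$}. Thus a point of $X_i(\kappa)$ is a place of $K_i$ together with an embedding of its residue field in $\kappa$. Fix a projective embedding of $X_1\times_{\F_p}X_2$.

\begin{defi}
We shall say that $(z_1,z_2)\in X_1(\kappa)\times X_2(\kappa)$ is \textit{matched} if the underlying places are $v$ and $\phi(v)$ for a visible place $v\notin S$.
\end{defi}

A matched pair remains matched if an automorphism of $\kappa$ is applied to $z_1$ alone.

\begin{prop}\label{curves}
There is $c>0$ such that, for every large $n$, at least $cQ$ matched pairs lie on an irreducible curve $Z_n\subseteq(X_1\times X_2)_\F$ of bounded degree, both of whose projections are nonconstant.
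\end{prop}

\begin{proof}
For a generator $a$ of $\kappa/k_n$, write $P_a\in k_n[t]$ for its minimal polynomial. Places in this proof are places of $K_{1,n}$ or $K_{2,n}$. Define two sets of generators:
\begin{itemize}
\item $\cA_0$ consists of those $a$ such that every zero of $P_a(f)$ is simple, has residue field isomorphic to $\kappa$, and does not lie over $S$;
\item $\cB$ consists of those $b$ such that every zero of $P_b(g)$ is simple, has residue field isomorphic to $\kappa$, and equals $\phi(v)$ for a place $v$ that is neither over $S$ nor a pole of $f$.
\end{itemize}
By $(*)$, the coverings of $\mathbb{P}^1_k$ given by $f$ and $g$ are separable, and their Galois closures have constant field $k$. So, by Chebotarev's theorem, a positive proportion of the elements of $\kappa$ have totally split fibers. The other conditions exclude $O(\sqrt{Q})$ elements. Hence $\#\cA_0,\#\cB\ge c_0Q$ for large $n$, with $c_0>0$ independent of $n$.

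For $b\in\cB$, write $D'_b$ for the divisor of zeros of $P_b(g)$, and $D_b\defeq\phi^{-1}(D'_b)$. The places of $D_b$ also have residue field isomorphic to $\kappa$. So
\[
W_b(X)\defeq\prod_{v\in D_b}N_{k(v)/k_n}(X-f(v))\in k_n[X]
\]
is monic of degree $d\deg g$. Put $C\defeq2d\max(\deg f,\deg g)$. Observe that
\begin{equation}\label{few}
\#\{b\in\cB\mid W_b(x)=0\}\le C\qquad\text{for every }x\in\F .
\end{equation}
Indeed, at most $\deg f$ places $v$ have $f(v)$ conjugate to $x$ over $k_n$, and each of them lies in $D_b$ for at most $d$ values of $b$.

Let $\varepsilon=1/(100C)$. Fix, independently of $n$, an integer $H\ge C/(\varepsilon c_0)$; the integer $M\defeq H^C$; a power $N\ge HM^2$ of $l$. For large $n$, the number $e\defeq(Q-1)/N$ is an integer.

For $a\in\cA_0$, let $\Sigma_a$ be the image under $\phi$ of the set of visible zeros and poles of $P_a(f)$. It has at most $2\deg f$ elements. Each has residue field isomorphic to $\kappa$ [a pole of $f$ is visible only when $d=1$], and we choose such isomorphisms over $k_n$. Note that $W_b(a)\neq0$ if and only if $D'_b$ is disjoint from $\Sigma_a$.

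\begin{quotation}
Claim \ref{curves}.A: For $a\in\cA_0$, there are $\gamma_a\in\kappa^\times$ and at most $C$ pairs $(y_i,r_i)\in\kappa\times\Z$, where each $y_i$ is conjugate over $k_n$ to $g(v')$ for some $v'\in\Sigma_a$, such that
\[
W_b(a)^e=\gamma_a\prod_i(y_i-b)^{er_i}
\]
for all $b\in\cB$ with $W_b(a)\neq0$. For such $b$, no $y_i$ equals $b$.
\end{quotation}

By class field theory, there is a character $G_{k_n(t)}^l\to\mu_N\subseteq\kappa^\times$, unramified outside $P_a$ and $\infty$, whose value at a monic irreducible polynomial $h\neq P_a$ is $h(a)^e$. Let $\chi$ be its pullback to $K_{1,n}$ along $f$, and let $\chi'\defeq\chi\circ\sigma^{-1}$. Then $\chi'$ is tame and unramified outside $\Sigma_a$. Since $\nu_v=1$ on $D_b$, we have
\[
W_b(a)^e=\chi(D_b)=\chi'(D'_b)
\]
whenever $W_b(a)\neq0$. Fix one $b_0\in\cB$ with $W_{b_0}(a)\neq0$. The function $h_b\defeq P_b(g)/P_{b_0}(g)$ has divisor $D'_b-D'_{b_0}$. Every homomorphism $\kappa^\times\to\mu_N$ is a power of $z\mapsto z^e$. So the reciprocity law for $K_{2,n}$ gives
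\[
\chi'(D'_b)=\chi'(D'_{b_0})\prod_{v'\in\Sigma_a}h_b(v')^{er_{v'}},
\]
with integers $r_{v'}$ independent of $b$. If $v'$ is a pole of $g$, then $h_b(v')=1$. Otherwise, writing $z\defeq g(v')\in\kappa$, we have
\[
0\neq P_b(z)=\prod_{j=0}^{d-1}(z-b^{q^j})=\prod_{j=0}^{d-1}(z^{q^{d-j}}-b)^{q^j}.
\]
This proves the claim.

We have no control over the exponents $r_i$, but only their classes modulo $N$ matter. By Dirichlet's approximation theorem, for each $a\in\cA_0$ there is an integer $m$ with $1\le m\le M$ such that $mr_i\equiv r'_i\pmod N$ and $|r'_i|\le N/H$ for all $i$. One value of $m$ serves for all $a$ in a subset $\cA\subseteq\cA_0$ with $\#\cA\ge c_0Q/M$. For $a\in\cA$ and $b\in\cB$, put
\[
u_a(Y)\defeq\gamma_a^m\prod_i(y_i-Y)^{er'_i},\qquad w_b(X)\defeq W_b(X)^{me}.
\]
Then
\[
\deg u_a\le\frac{CQ}{H}\le\varepsilon\cdot\#\cB,\qquad\deg w_b\le\frac{CMQ}{N}\le\frac{CQ}{HM}\le\varepsilon\cdot\#\cA .
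\]
This is condition (a) of \S 4, and (b) is clear. Condition (c) holds with exceptional set $\{W_b(a)=0\}$, by the claim and (\ref{few}). Condition (d) also follows from (\ref{few}). So Theorem \ref{interp} applies for large $n$, with $\lambda=M/c_0$. It gives an integer $s$ and a polynomial $\Phi$ of bounded degree.

In case (1), each resulting pair $(x,b)$ has the form $(f(z_1),g(z_2))$ for a matched pair $(z_1,z_2)$, by the definition of $W_b$. In case (2), the same holds for $(a,y)$, unless $y$ arises from a pole of $f$. There are at most $C$ such $y$, and they account for boundedly many $a$. In either case, we apply the automorphism $x\mapsto x^{p^s}$ of $\kappa$ to $z_1$. We obtain at least $c_0Q/(2M)-O(1)$ distinct matched pairs on the curve $\Phi(f,g)=0$. This curve has bounded degree. None of its components is vertical or horizontal, since $\Phi$ is irreducible and involves both variables. Take for $Z_n$ a component that contains the largest number of matched pairs.
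\end{proof}

\begin{prop}\label{onecurve}
There are an integer $m\ge1$ and an irreducible curve $Z\subseteq(X_1\times X_2)_\F$ such that the projections $\pi_1,\pi_2$ from the normalization of $Z$ are nonconstant and satisfy $\pi_1^{-1}(v)=\pi_2^{-1}(\phi(v))$, as sets, for every $m$-visible place $v$ of $K_1$.
\end{prop}

\begin{proof}
Choose an integer $C_1$ that bounds the degree of $Z_n$, the genus of its normalization $\widetilde{Z}_n$, the number of its singular points, and the degrees of its projections. For large $n$, the curve $Z_n$ has more than $C_1^2$ points over $\kappa$. By B\'ezout's theorem, it equals its conjugates over $\kappa$, so it is defined over $\kappa$.

Let $\chi$ be a fixed character of finite order of $G_{K_1}^l$, and write $\chi'\defeq\chi\circ\sigma^{-1}$. Consider the tame character $\theta_\chi\defeq\pi_1^*\chi/\pi_2^*\chi'$ of the function field $\kappa(Z_n)$.

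\begin{quotation}
Claim \ref{onecurve}.A: For large $n$, the order $o$ of $\theta_\chi$ is at most $2/c$.
\end{quotation}

Let $z$ be a smooth point of $Z_n$ that is a matched pair, lying over a place $v$ where $\chi$ is unramified. Since $\nu_v=1$ and $d_v=d_{v'}$, we have $\theta_\chi(F_z)=1$. So at least $cQ-O(1)$ rational points split completely in the cyclic covering of $\widetilde{Z}_n$ defined by $\theta_\chi$. In particular, this covering is geometrically connected. Its genus is bounded, and the Weil bound gives $o(cQ-O(1))\le Q+O(\sqrt{Q})$. The claim follows.

Choose $m\ge1$ with $l^m>2C_1/c$, and let $v$ be $m$-visible. By (GW), there are characters $\chi_1,\chi_2$ of order $l^m$ that are totally ramified at $v$ and have no other ramified place in common. Then $\phi(v)$ is the only place at which both $\chi'_1$ and $\chi'_2$ ramify. Suppose that a point $z$ of $\widetilde{Z}_n$ lies over $v$ but not over $\phi(v)$. Then some $\chi'_j$ is unramified at $\pi_2(z)$, so $\theta_{\chi_j}$ has order at least $l^m/C_1>2/c$ on the inertia group at $z$. By the claim, this cannot happen for large $n$. The same argument applies with $K_1$ and $K_2$ interchanged. Hence $\pi_1^{-1}(v)=\pi_2^{-1}(\phi(v))$ on $\widetilde{Z}_n$ for all $n$ beyond a bound depending on $v$.

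Now fix $C_1^2+1$ places $v$ that are $m$-visible. For large $n$, the curve $Z_n$ meets each of the disjoint finite sets $(v\times\phi(v))(\F)$. So infinitely many $Z_n$ pass through the same $C_1^2+1$ points. By B\'ezout's theorem, these are all equal to one curve $Z$, which has the required property.
\end{proof}

\section{The pro-$l$ Neukirch-Uchida theorem for function fields}

It remains to turn the curve of Proposition \ref{onecurve} into an isomorphism of fields and to pass to the limit. We keep the notation of Proposition \ref{corr}.

\begin{defi}
We shall say that an isomorphism $\tau:K_2\isoto K_1$ is \textit{compatible} with $\sigma$ if, for some $m\ge1$, every $m$-visible place $v$ of $K_1$ pulls back under $\tau$ to $\phi(v)$.
\end{defi}

\begin{prop}\label{base}
If condition $(*)$ of \S 5 holds, then there is exactly one isomorphism $K_2\isoto K_1$ compatible with $\sigma$.
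\end{prop}

\begin{proof}
Let $m$ and $Z$ be as in Proposition \ref{onecurve}. The projections embed $K_1$ and $K_2$ in $\F(Z)$. Their compositum $L$ is a function field, finite over each of them. A place of $L$ lies over an $m$-visible place $v$ of $K_1$ if and only if it lies over $\phi(v)$. Write $e_i$ for the inseparable degree of $L/K_i$. For all but finitely many such $v$, every place of $L$ above $v$ has ramification index $e_1$ over $K_1$ and $e_2$ over $K_2$. Call these $v$, and the corresponding $\phi(v)$, \textit{good}.

Let $v\neq w$ be good places of $K_1$. By finiteness of the class number, there is $h\in K_1^\times$ with divisor $iv-jw$ for some $i,j>0$. The divisor of $h^{e_2}$ on $L$ is the pullback of $e_1(i\phi(v)-j\phi(w))$. The latter therefore has degree zero, and a multiple of it is principal. Since the nonzero constants of $L$ are roots of unity, a positive power of $h$ lies in $K_0\defeq K_1\cap K_2$. It follows that $K_0$ is a function field, and that distinct good places of $K_1$, or of $K_2$, have distinct restrictions to $K_0$.

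By Chebotarev's theorem, infinitely many places of $K_0$ split completely both in $K_0(\mu_{l^m})$ and in the separable closure of $K_0$ in $K_i$. The places of $K_i$ above them are $m$-visible, and almost all are good. Hence $K_i/K_0$ is purely inseparable for $i=1,2$. Thus $K_0$ is the field of $p^{j_i}$-th powers in $K_i$ for some $j_i\ge0$. The map $x\mapsto x^{p^{j_2-j_1}}$ is then an isomorphism $K_2\isoto K_1$. It is compatible with $\sigma$, because $v$ and $\phi(v)$ have the same restriction to $K_0$.

Two compatible isomorphisms differ by an automorphism $\alpha$ of $K_1$ that fixes all $m$-visible places, for some $m$. The group $\Aut(K_1)$ is finite. Some $m$-visible place of the fixed field of $\alpha$ splits completely in $K_1$, and $\alpha$ fixes the places above it. So $\alpha$ is the identity.
\end{proof}

\begin{thm}\label{main}
Let $K_1,K_2$ be function fields, with $K_1$ of characteristic $\neq l$. Then every isomorphism $\sigma:G_{K_1}^l\isoto G_{K_2}^l$ is induced by a unique isomorphism $K_2(l)\isoto K_1(l)$.
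\end{thm}

\begin{proof}
Consider the finite Galois subextensions $L_1$ of $K_1(l)/K_1$ such that the restriction $G_{L_1}^l\isoto G_{L_2}^l$ of $\sigma$ satisfies $(*)$. They are cofinal, as noted at the beginning of \S 5. For each of them, Proposition \ref{base} gives a unique compatible isomorphism $\tau_L:L_2\isoto L_1$. For $\gamma\in G_{K_1}^l$, the isomorphism $\gamma\circ\tau_L\circ\sigma(\gamma)^{-1}$ is also compatible, because $\phi$ is equivariant. Hence
\[
\gamma\circ\tau_L=\tau_L\circ\sigma(\gamma).
\]
If $L_1\subseteq L'_1$, this identity for $\tau_{L'}$ shows that $\tau_{L'}$ maps $L_2$ onto $L_1$. The restriction is compatible, since a place above an $m$-visible place is $m$-visible. So it equals $\tau_L$. The union of the $\tau_L$ is an isomorphism that induces $\sigma$.

Conversely, an isomorphism that induces $\sigma$ transports decomposition groups as $\sigma$ does, and hence acts as $\phi$ on visible places. It therefore restricts to $\tau_L$ on each $L_2$.
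\end{proof}

\begin{thm}\label{closed}
Let $K_1,K_2$ be as in Theorem \ref{main}; $\Omega_i/K_i$ Galois extensions with $\Omega_i$ $l$-closed. Then every isomorphism $\sigma:\Gal(\Omega_1/K_1)\isoto\Gal(\Omega_2/K_2)$ is induced by a unique isomorphism $\Omega_2\isoto\Omega_1$.
\end{thm}

\begin{proof}
Let $L_i\subseteq\Omega_i$ be finite Galois extensions of $K_i$ that correspond under $\sigma$. Since $\Omega_i$ is $l$-closed, it contains $L_i(l)$, and $G_{L_i}^l$ is the maximal pro-$l$ quotient of $\Gal(\Omega_i/L_i)$. So $\sigma$ gives an isomorphism $G_{L_1}^l\isoto G_{L_2}^l$. By Theorem \ref{main}, it is induced by a unique $\tau_L:L_2(l)\isoto L_1(l)$. For $\gamma\in\Gal(\Omega_1/K_1)$, the map $\gamma\circ\tau_L\circ\sigma(\gamma)^{-1}$ induces the same isomorphism, and hence equals $\tau_L$. As in the previous proof, equivariance and uniqueness show that the $\tau_L$ agree under restriction. Their union induces $\sigma$. Any isomorphism that induces $\sigma$ restricts to each $\tau_L$, so it is equal to this union.
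\end{proof}

\begin{cor}\label{sigma}
Let $K_1$ be a function field of characteristic $p$; $\Sigma$ a set of prime numbers. Then the following are equivalent:
\begin{itemize}
\item[(1)] $\Sigma$ contains a prime other than $p$.
\item[(2)] For every function field $K_2$, the natural map
\[
\Isom(K_2,K_1)\to\OutIsom(G_{K_1}^\Sigma,G_{K_2}^\Sigma)
\]
is bijective.
\item[(3)] Every function field $K_2$ with $G_{K_2}^\Sigma\cong G_{K_1}^\Sigma$ is isomorphic to $K_1$.
\end{itemize}
\end{cor}

\begin{proof}
Suppose that (1) holds, and take $l\in\Sigma\setminus\{p\}$. The maximal pro-$\Sigma$ extensions $\Omega_i$ of $K_i$ are $l$-closed. By Theorem \ref{closed}, isomorphisms of the Galois groups correspond bijectively to isomorphisms $\Omega_2\isoto\Omega_1$ that carry $K_2$ onto $K_1$. Dividing both sets by the action of $G_{K_2}^\Sigma$ gives (2). Clearly (2) implies (3).

Finally, suppose that $\Sigma\subseteq\{p\}$. For every function field $K$ of characteristic $p$, the group $G_K^\Sigma$ is trivial if $\Sigma=\emptyset$, and is free pro-$p$ of countably infinite rank if $\Sigma=\{p\}$ [cf.\ \cite{NSW}, Chapter VI, \S 1]. It does not depend on $K$, so (3) fails.
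\end{proof}

\end{document}
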